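\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\add}{add}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\DD}{\mathcal{D}}
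\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title[Automorphisms and Picard groups]{Automorphisms and Picard groups of symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all isomorphisms between spherical symplectic reflection algebras, for every finite group $\Gamma\subset Sp(V)$ and all parameters. In particular, the automorphism group of the spherical algebra $B_c$ is the stabilizer of its parameter in the group of Poisson automorphisms of $V/\Gamma$. For trivial $\Gamma$ this is the statement conjectured by Belov-Kanel and Kontsevich. We also determine the Picard group of the full algebra $H_c$ up to finite index, and show that every Morita equivalence is the composition of a quantized symplectomorphism and a Harish-Chandra bimodule. The proofs combine reduction modulo large primes with an estimate from pluripotential theory.
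\end{abstract}

\maketitle

\section{Introduction}

Let $(V,\omega)$ be a complex symplectic vector space of dimension $N=2n$, and let $\Gamma\subset Sp(V)$ be a finite group. Let $S$ be the set of $s\in\Gamma$ such that $1-s$ has rank $2$. For $s\in S$, let $\omega_s$ be the form that agrees with $\omega$ on $\im(1-s)$ and has kernel $\ker(1-s)$. To a conjugation invariant function $c:S\to\CC$, Etingof and Ginzburg \cite{EG} attach the symplectic reflection algebra $H_c$. It is the quotient of $T(V)\#\Gamma$ by the relations
$$[u,u']=\omega(u,u')+\sum_{s\in S}c(s)\omega_s(u,u')s,\qquad u,u'\in V.$$
Its spherical subalgebra is $B_c=eH_ce$, where $e=|\Gamma|^{-1}\sum_{g\in\Gamma}g$. Identifying $\Sym(V)$ with $\CC[V]$, we have $\gr H_c=\CC[V]\#\Gamma$ and $\gr B_c=\CC[V]^\Gamma$. In particular $B_0=A(V)^\Gamma$, where $A(V)$ is the Weyl algebra. All isomorphisms and equivalences below are linear over the ground field.

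The isomorphism and Morita equivalence problems for these algebras have two parts. The first is to find the pairs of parameters that give equivalent algebras. This was done by Berest, Etingof and Ginzburg \cite{BEG} for symmetric groups and transcendental $c$, and by Tikaradze \cite{T} for Morita equivalence and products of finite subgroups of $SL_2(\CC)$. The second is to describe all the equivalences, and so to compute automorphism and Picard groups. This second part is our subject.

For $\dim V=2$, automorphism groups were found by Dixmier \cite{D1,D2}, Bavula and Jordan \cite{BJ}, and Levy \cite{Le}, and were compared with Poisson automorphism groups by Castellan \cite{C}. Stafford \cite{S} proved that every autoequivalence of the first Weyl algebra comes from an automorphism. In higher dimension the work has concentrated on $\Gamma=1$. Belov-Kanel and Kontsevich \cite{BK} conjectured that $\Aut(A(V))$ is isomorphic to the group of polynomial symplectomorphisms of $V$. A proof is given in a preprint of Kanel-Belov, Elishev and Yu \cite{KEY}, and Dodd \cite{Do} proved the corresponding statement for $\Pic(A(V))$. For general $\Gamma$, the action of $\Pic(H_0)$ on $K_0$ in positive characteristic is described in \cite[Theorem 3.2]{T}. We treat all $\Gamma$ and all $c$, without using the results of \cite{KEY} or \cite{Do}.

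Let $G$ be the group of Poisson automorphisms of $\CC[V]^\Gamma$. The free locus of $\Gamma$ in $V$ is the universal cover of the smooth locus of $V/\Gamma$. Hence every automorphism of $V/\Gamma$ lifts to $V$, and $G$ is the quotient by $\Gamma$ of the group of polynomial symplectomorphisms normalizing $\Gamma$. Let $G^\circ$ be the image of those that commute with $\Gamma$. It is the kernel of $G\to\Out(\Gamma)$. Taking derivatives at the origin shows that every coset of $G^\circ$ contains a linear map. The finite group $G/G^\circ$ acts on the parameters $c$.

Write $c\sim c'$ if there is a filtered isomorphism $B_c\to B_{c'}$ inducing the identity on $\CC[V]^\Gamma$. By Losev \cite{L1}, the equivalence classes are the orbits of the Namikawa--Weyl group, an explicit finite group of affine transformations. Here is our main result.

\begin{theorem}\label{main}
For every $(V,\Gamma)$ and every $c$ there is an isomorphism of groups
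$$\Aut(B_c)\cong\{g\in G: gc\sim c\}.$$
More generally, there are bijections $\Iso(B_c,B_{c'})\cong\{g\in G:gc\sim c'\}$, which can be chosen compatibly with composition for $c,c'$ in any given countable set.
\end{theorem}

Thus every polynomial symplectomorphism commuting with $\Gamma$ can be quantized at every value of $c$. Together with the filtered isomorphisms, these quantizations generate all isomorphisms.

We call a $B_{c'}$-$B_c$-bimodule \emph{Harish-Chandra} if it has a bimodule filtration, bounded below, whose associated graded is finitely generated and carries equal left and right actions of $\CC[V]^\Gamma$. An invertible $H_{c'}$-$H_c$-bimodule $M$ is called Harish-Chandra if $eMe$ is. Let $\Gamma^*$ be the character group of $\Gamma$.

\begin{theorem}\label{morita}
Let $A_c$ stand for either $H_c$ or $B_c$, and let $c,c'$ be arbitrary.
\begin{enumerate}
\item There is a homomorphism $\Pic(A_c)\to G$ whose kernel embeds in $\Gamma^*$. It has a homomorphic section $g\mapsto M_g$ over $G^\circ$. So $G^\circ$ is a subgroup of $\Pic(A_c)$ of index at most $|\Gamma^*|\,|\Out(\Gamma)|$.
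\item Every Morita equivalence from $A_c$ to $A_{c'}$ is the composition of some $M_g$, an isomorphism $A_c\to A_{\ell c}$ given by an element $\ell\in Sp(V)$ normalizing $\Gamma$, and an invertible Harish-Chandra bimodule.
\end{enumerate}
\end{theorem}

For rational Cherednik algebras of type A the answer takes the following form. We normalize $c$ as in \cite{BEG}.

\begin{theorem}\label{typeA}
Let $\Gamma=S_m$ with $m\geq3$, acting on $V=\mathfrak h\oplus\mathfrak h^*$. For every $c\in\CC$, the group $\Aut(B_c)$ is isomorphic to the group $G$ of $S_m$-equivariant polynomial symplectomorphisms of $V$, and $\Pic(H_c)$ is isomorphic to $G$ or to $G\times\mathbb Z/2\mathbb Z$. Moreover, $B_c\cong B_{c'}$ if and only if $c'\in\{c,-1-c\}$.
\end{theorem}

The maps to $G$ are obtained by restricting to the center in large characteristic, as in \cite{BK,Ts}. From \cite{T} we take the idea of choosing reductions in which $c$ lands in $\mathbb F_p$. The construction involves an ultrafilter, and we do not claim that it is independent of this choice. We also leave open whether $M_g\in\Pic(H_c)$ always comes from an automorphism of $H_c$.

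The main difficulty is surjectivity. A symplectomorphism gives a second degree function on $V$. In characteristic $p$, the reduced norm turns it into a second filtration on $B_c$, and we must show that its terms have the expected dimensions. We join the two degree functions by a family of filtrations that only involve divisors at infinity along which the Poisson bracket lowers pole orders (Section 2). Dimensions can then be compared along the family (Section 3). The relevance of such divisors to quantization was pointed out by Kontsevich \cite{K}.

\section{Divisors at infinity}

Fix linear coordinates $x=(x_1,\dots,x_N)$ on $V$ and a polynomial symplectomorphism $\phi$ commuting with $\Gamma$. Put $y_i=x_i\circ\phi$. Let $v(f)$ and $v'(f)$ be the degrees of a polynomial $f$ in $x$ and in $y$. Fix an integer $d\geq2$ with $v\leq dv'$ and $v'\leq dv$.

Let $E$ be a prime divisor on a smooth variety birational to $V$, and let $w_E(f)$ be the order of the pole of a rational function $f$ along $E$. A rational vector field $\xi$ is \emph{logarithmic} if $w_E(\xi f)\leq w_E(f)$ for all $f$. Such fields form a free module over the local ring of $E$. It has a basis $\xi_1,\dots,\xi_N$ with $\omega(\xi_i,\xi_j)=0$ unless $|i-j|=n$. Put
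\begin{equation}\label{widths}
\lambda_i=\lambda_{i+n}=w_E(\omega(\xi_i,\xi_{i+n})),\qquad \kappa(E)=\sum_{i=1}^n\lambda_i,\qquad \mu(E)=\min_i\lambda_i.
\end{equation}
Then $\kappa(E)$ and $\kappa(E)-\mu(E)$ are the pole orders of $\omega^n$ and $\omega^{n-1}$, viewed as logarithmic forms.

\begin{defin}
The divisor $E$ is \emph{admissible} if $\mu(E)>0$.
\end{defin}

The coordinates $x$ and $y$ give two embeddings of $V$ in projective space. Both hyperplanes at infinity are admissible, with all $\lambda_i=2$. Let $Y$ be a smooth projective compactification of $V$ dominating both, with simple normal crossing boundary $\Delta=\sum E_i$. Let $\Pi_x$ and $\Pi_y$ be the pullbacks of the two hyperplanes; both have support $\Delta$. We write $L(E)$ for the coefficient of $E$ in a divisor $L$. Taking $K_Y=\operatorname{div}(\omega^n)$, we have
\begin{equation}\label{canonical}
K_Y+\Delta=-\sum\kappa(E_i)E_i,\qquad \kappa(E_i)\leq N\min(\Pi_x(E_i),\Pi_y(E_i)).
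\end{equation}

The goal of this section is the following result.

\begin{theorem}\label{path}
For every integer $m\geq1$ there exist a $\Gamma$-equivariant compactification $Y$ as above and $\Gamma$-invariant nef $\QQ$-divisors
$$(m+N)\Pi_y=L_0\leq L_1\leq\dots\leq L_l=d(m+N)\Pi_x$$
with the following property. If $L$ is a $\QQ$-divisor on one of the segments $[L_j,L_{j+1}]$, then every non-admissible component of $\Delta$ lies in the stable base locus of $K_Y+\Delta+L$.
\end{theorem}

The proof bounds the poles of $\omega^{n-1}$ in terms of those of $\omega^n$, in the spirit of the extension theorem of Kebekus and Schnell \cite{KS}. The filtrations involved need not be finitely generated, so we work with an extremal plurisubharmonic function.

Put $a=d(m+N)$ and $\gamma=2/(da)$. Fix a rational number $b\in[m+N,da]$, and put $\chi(f)=\max(v(f)/a,\,v'(f)/b)$. For a large real number $r$, let $R_1=e^{r/a}$, $R_2=e^{r/b}$ and
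$$\rho_1=\frac a2\log\Bigl(1+\frac{|x|^2}{R_1^2}\Bigr),\qquad \rho_2=\frac{|y|^2}{R_2^2},\qquad h=\min(\rho_1,\rho_2).$$
Let $\varphi\geq0$ be the largest plurisubharmonic function on $V$ with $\varphi\leq h$. Below, $C$ denotes positive constants independent of $r$, and $dV$ is Lebesgue measure. It is the same in the coordinates $x$ and $y$.

The second part of the next lemma follows Demailly's approximation method \cite{De}.

\begin{lemma}\label{level}
\begin{enumerate}
\item For every nonzero polynomial $f$ we have $\log|f|\leq\chi(f)(\varphi+r)+C$. In particular $\varphi$ is an exhaustion function.
\item For every $\epsilon>0$ there is a finite set $\mathcal F$ of polynomials such that, for any $C_0$ and all large $r$, we have $\varphi\leq\epsilon r$ on the set
$$\{z\in V: |f(z)|\leq C_0e^{r\chi(f)}\text{ for all }f\in\mathcal F\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\log|f|\leq v(f)\log^+|x|+C\leq\chi(f)(r+\rho_1)+C$, and likewise for $\rho_2$. So for nonconstant $f$, the function $(\log|f|-C)/\chi(f)-r$ is a plurisubharmonic minorant of $h$.

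(2) Fix an integer $k$. Choose a basis $\{f_i\}$ of the polynomials with $v\leq ka+N+1$ that is adapted to both filtrations $v$ and $v'$. Let $\mathcal F$ consist of the $f_i$ and the $x_i$, and let $z$ lie in the given set. By the Ohsawa--Takegoshi theorem \cite{De}, there is an entire function $F$ with
$$F(z)=e^{k\varphi(z)},\qquad\int_V|F|^2e^{-2k\varphi}(1+|x-x(z)|^2)^{-N-1}dV\leq C.$$
Since $\varphi\leq\rho_1$, the mean value inequality shows that $F$ is a polynomial with $v(F)\leq ka+N+1$. Write $F=\sum c_if_i$.

On $\{|x|\leq2R_1\}\cup\{|y|\leq2R_2\}$ we have $\varphi\leq C$ and $|x-x(z)|\leq e^{Cr}$. Applying the mean value inequality in both coordinate systems gives $|F|\leq Ce^{C_1r}$ on $\{|x|\leq R_1\}\cup\{|y|\leq R_2\}$, where $C_1$ does not depend on $k$. In either coordinate system the leading forms of the $f_i$ are linearly independent. So for large $r$,
$$|c_i|\,e^{r\chi(f_i)}=|c_i|\max\bigl(R_1^{v(f_i)},R_2^{v'(f_i)}\bigr)\leq Ce^{C_1r}.$$
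Hence $e^{k\varphi(z)}\leq Ce^{C_1r}$, and it suffices to take $k>C_1/\epsilon$.
\end{proof}

Let $T=\omega^{n-1}\wedge\overline{\omega}^{\,n-1}$. We identify Hermitian forms with real $(1,1)$-forms. For semipositive forms $Q=\sum|\ell_i|^2$ and $Q'=\sum|\ell'_j|^2$, where $\ell_i,\ell'_j$ are linear, the product $T\wedge Q\wedge Q'$ is a fixed positive multiple of $\sum|\{\ell_i,\ell'_j\}|^2dV$. In particular it is nonnegative, and
$$\|Q\|=\Bigl(\sum_{i,j}|\{\ell_i,\ell_j\}|^2\Bigr)^{1/2}$$
is a continuous increasing function of $Q$. The next lemma is the key estimate.

\begin{lemma}\label{hessian}
The function $\varphi$ is of class $C^{1,1}$, and almost everywhere
$$\|dd^c\varphi+d\varphi\wedge d^c\varphi\|\leq Cre^{-\gamma r}.$$
\end{lemma}

\begin{proof}
Put $Q_1=|dx|^2/R_1^2$ and $Q_2=|dy|^2/R_2^2$. Since $\phi$ is symplectic, $\|Q_i\|=CR_i^{-2}\leq Ce^{-\gamma r}$ at every point. The set $\{\rho_2\leq\rho_1\}$ is compact, and $\rho_2\leq Cr$ on it. Therefore
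\begin{equation}\label{active}
dd^c\rho_i\leq CQ_i\quad\text{and}\quad|\partial\rho_i|^2\leq CrQ_i\qquad\text{wherever }h=\rho_i.
\end{equation}

Regularity follows from the translation argument of \cite{BT}. The function $h$ is Lipschitz and satisfies $h(z+u)+h(z-u)\leq2h(z)+C_r|u|^2$ for $|u|\leq1$. Averages of translates of $\varphi$ are plurisubharmonic, so $\varphi$ inherits both properties. Its real Hessian is thus bounded above and has nonnegative trace, hence is bounded.

Let $z_0$ be a point where $\varphi$ is twice differentiable, and let $\epsilon>0$. Choose a bounded smooth function $\psi$ that equals, near $z_0$, the second Taylor polynomial of $\varphi$ minus $\epsilon|z-z_0|^2$. We can arrange that $\varphi-\psi\geq\epsilon'\min(1,|z-z_0|^2)$ for some $\epsilon'>0$. On the Hardy space $H^2$ of maps from the unit disc to $V$, consider the continuous functional
$$J(f)=\int_{|\zeta|=1}h(f(\zeta))-\psi(f(0)),$$
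where the circle has mass one. We have $J(f)\geq(\varphi-\psi)(f(0))\geq0$. By Poletsky's theorem \cite{P}, $\varphi(z_0)$ is the infimum of $\int h\circ f$ over holomorphic discs centered at $z_0$. So $\inf J=0$.

Stegall's variational principle \cite{St} says that a continuous function on a Hilbert space, bounded below by $\eta\|f\|^2$ with $\eta>0$, attains its minimum after an arbitrarily small linear perturbation. So for each $\eta>0$ there is $f_1\in H^2$ with $\|f_1\|\leq\eta$ such that
$$J(f)+\eta\|f\|^2+\operatorname{Re}\langle f,f_1\rangle$$
has a minimizer $f$. As $\eta\to0$, both $J(f)$ and $\eta\|f\|^2$ tend to zero. In particular $f(0)\to z_0$.

Choose $i(\zeta)\in\{1,2\}$ measurably with $h(f(\zeta))=\rho_{i(\zeta)}(f(\zeta))$, and let $Q_\zeta$ be the value of $Q_{i(\zeta)}$ at $f(\zeta)$. These forms are bounded above and below by positive constants depending only on $r$. By the Wiener--Masani factorization theorem \cite{WM}, there is a holomorphic matrix function $U$ on the disc, with $U$ and $U^{-1}$ bounded in terms of $r$, whose columns are $Q_\zeta$-orthonormal at almost every boundary point. Let $\ell_j(\zeta)$ be the rows of $U(\zeta)^{-1}$, and put $Q_0=\sum|\ell_j(0)|^2$. The brackets $\{\ell_j(\zeta),\ell_k(\zeta)\}$ are bounded holomorphic functions of $\zeta$. The maximum principle therefore gives $\|Q_0\|\leq Ce^{-\gamma r}$.

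For $t\in\CC^N$ put $f_t=f+Ut$. Since $h\leq\rho_i$, the smooth function
$$t\mapsto\int\rho_{i(\zeta)}(f_t(\zeta))-\psi(f_t(0))+\eta\|f_t\|^2+\operatorname{Re}\langle f_t,f_1\rangle$$
has a minimum at $t=0$. Its differential vanishes there and its Levi form is semipositive. The last two terms contribute $o(1)$ to both as $\eta\to0$. So \eqref{active} gives
$$dd^c\psi+d\psi\wedge d^c\psi\leq CrQ_0\quad\text{at }f(0)$$
for small $\eta$, with $C$ independent of $z_0$, $\epsilon$ and $\eta$. For fixed $r$ the forms $Q_0$ stay in a bounded set. Letting $\eta\to0$ and then $\epsilon\to0$ along subsequences proves the estimate at $z_0$.
\end{proof}

We deduce an inequality of Chern--Levine--Nirenberg type.

\begin{lemma}\label{CLN}
For every smooth plurisubharmonic function $F\geq0$ on $V$ and every real $t$,
$$\int_{\varphi<t}(dd^cF)^2\wedge T\leq Cr^2e^{-2\gamma r}\int_{\varphi\leq t+2}F^2\,dV.$$
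\end{lemma}

\begin{proof}
Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\vartheta_1=\vartheta(\varphi-t)$, $\vartheta_2=\vartheta(\varphi-t-1)$ and $\Theta=dd^ce^{\varphi-t}$. Then $dd^c\vartheta_i\leq C\Theta$ and $2F\,dd^cF\leq dd^c(F^2)$. Suppose first that $\varphi$ is smooth. As $T$ is closed, integrating by parts twice gives
\begin{align*}
\int\vartheta_1(dd^cF)^2\wedge T&=\int F\,dd^c\vartheta_1\wedge dd^cF\wedge T\leq C\int\vartheta_2\,dd^c(F^2)\wedge\Theta\wedge T\\
&=C\int F^2dd^c\vartheta_2\wedge\Theta\wedge T\leq C\int_{\varphi\leq t+2}F^2\,\Theta^2\wedge T.
\end{align*}
The resulting inequality holds for $\varphi\in C^{1,1}$ by mollification and dominated convergence. Now apply Lemma \ref{hessian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
Choose $\epsilon>0$ with $(1+\epsilon)^2<1+\gamma$, and rational numbers $m+N=b_0<\dots<b_l=da$ with $b_{j+1}\leq(1+\epsilon)b_j$. Let $\chi_j$ and $\mathcal F_j$ be given by Lemma \ref{level} for $b=b_j$. For a sufficiently divisible integer $M$, put
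$$\mathcal L_j=\{f\in\CC[V]:\chi_j(f)\leq M\}.$$
These spaces are $\Gamma$-stable and contain $1$. Choose an equivariant $Y$ on which they all define morphisms. Define $L_j$ by requiring that $\mathcal L_j$ generate $\OO_Y(ML_j)$. The $L_j$ are invariant, nef and increasing, and $L_0$, $L_l$ are as stated. If $f\in\mathcal F_j$ is nonconstant, then $f^{M/\chi_j(f)}\in\mathcal L_j$. So for every component $E$ of $\Delta$,
\begin{equation}\label{inside}
w_E(f)\leq\chi_j(f)L_j(E),\qquad f\in\mathcal F_j.
\end{equation}

Let $L\in[L_j,L_{j+1}]$, and suppose that the component $E$ is not in the stable base locus of $K_Y+\Delta+L$. Then there are an integer $k>0$ and a polynomial $g$ such that $w_{E_i}(g)\leq k(L(E_i)-\kappa(E_i))$ for all $i$, with equality for $E$. We must show that $\mu(E)>0$. We use the function $\varphi$ attached to $b=b_j$.

\emph{Upper bound.} Cover $Y$ by finitely many coordinate polydiscs in which the components of $\Delta$ are given by $z_i=0$. In each of them,
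$$|g|^{2/k}dV\leq C\prod|z_i|^{-2L_{j+1}(E_i)}\cdot\frac{|dz_1\cdots dz_N|^2}{\prod|z_i|^2},$$
where the products run over the boundary components. Also, $\prod|z_i|^{-ML_{j+1}(E_i)}$ is comparable to the maximum of $|f|$ over a basis of $\mathcal L_{j+1}$. For such $f$ we have $\chi_j(f)\leq(1+\epsilon)M$. So Lemma \ref{level}(1) gives
$$\prod|z_i|^{-L_{j+1}(E_i)}\leq Ce^{(1+\epsilon)^2r}\quad\text{on }\{\varphi\leq\epsilon r+3\}.$$
All coefficients of $L_{j+1}$ are positive, so each boundary coordinate satisfies $|z_i|\geq e^{-Cr}$ there. Hence
\begin{equation}\label{upper}
\int_{\varphi\leq\epsilon r+3}|g|^{2/k}dV\leq Cr^Ne^{2(1+\epsilon)^2r}.
\end{equation}

\emph{Lower bound.} Choose local coordinates $z_i=p_i/p_0$ centered at a general point of $E$, where the $p_i$ are polynomials and $E=\{z_1=0\}$. We may assume that near this point $p_0$ and $g$ are powers of $z_1$ times units, and that $z_1^{\kappa(E)-\mu(E)}\omega^{n-1}$ is a nowhere vanishing logarithmic form. Put $\varrho=e^{-r/L_j(E)}$ and
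$$W=\{\varrho<|z_1|<2\varrho,\ \ |z_i|<\epsilon_0\text{ for }i>1\},$$
with $\epsilon_0$ small and fixed. By \eqref{inside} and Lemma \ref{level}(2), $\varphi\leq\epsilon r$ on $W$ for large $r$. Consider
$$F=|g|^{1/k}\bigl(|p_0|^2+|p_1/\varrho|^2+|p_2|^2+\dots+|p_N|^2\bigr)^{1/r}.$$
Its logarithm is plurisubharmonic. The second factor is at most $C$ on $\{\varphi\leq\epsilon r+3\}$ and at least $C^{-1}$ on $W$. In the coordinates $\zeta=(z_1/\varrho,z_2,\dots,z_N)$, the region $W$ does not depend on $r$, and on it
$$dd^cF\geq F\,dd^c\log F=\frac Fr\,dd^c\log(1+|\zeta|^2).$$
Since $w_E(g)/k+\kappa(E)=L(E)$, it follows that
\begin{equation}\label{lower}
\int_W(dd^cF)^2\wedge T\geq C^{-1}r^{-2}\varrho^{-2(L(E)-\mu(E))}.
\end{equation}

Apply Lemma \ref{CLN} with $t=\epsilon r+1$ to mollifications of $F$. Comparing \eqref{upper} with \eqref{lower} as $r\to\infty$, we get
$$\frac{L(E)-\mu(E)}{L_j(E)}\leq(1+\epsilon)^2-\gamma<1.$$
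Thus $\mu(E)>L(E)-L_j(E)\geq0$.
\end{proof}

\section{Orders in the Weyl skew field}

In this section $V$ and $\Gamma$ are defined over an algebraically closed field $\kk$ of characteristic $p>\max(2,|\Gamma|)$. Put $K=\kk(V)$ and $q=p^n$. We identify the center of $A(V)$ with $\kk[V]^p$ by matching the $p$-th powers of linear generators. Let $\DD$ be the skew field of fractions of $A(V)$. It has dimension $q^2$ over its center $K^p$. We denote its reduced norm by $\nu:\DD\to K^p\subset K$.

We recall some standard facts (see \cite{BK,BMR,OV}). For a one-form $\theta$ on $V$, let $\MM_\theta$ be the quotient of the ring of crystalline differential operators on $V$ by the relations
$$\xi^p-\xi^{[p]}=\theta(\xi)^p,$$
where $\xi$ runs over vector fields and $\xi^{[p]}$ is the $p$-th power as a derivation. This is an Azumaya algebra over $\kk[V]^p$, and its Brauer class is additive in $\theta$. It splits exactly when some line bundle with flat connection has $p$-curvature $\xi\mapsto\theta(\xi)^p$.

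\begin{lemma}\label{brauer}
\begin{enumerate}
\item There is a one-form $\alpha$ with linear coefficients and $d\alpha=\pm\omega$ such that $\MM_\alpha\cong A(V)\otimes\Mat_q(\kk)$ over $\kk[V]^p$.
\item A polynomial automorphism $\psi$ of $V$ of degree less than $p/2$ preserves the Brauer class of $\DD$ if and only if it preserves $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements $u_i=\partial_i-\alpha(\partial_i)$ satisfy $u_i^p=0$ and $[u_i,u_j]=-d\alpha(\partial_i,\partial_j)$, so they generate $\Mat_q(\kk)$. Adding a suitable linear combination of the $u_j$ to $x_i$, we get an element $\hat x_i$ that commutes with all $u_j$ and satisfies $\hat x_i^p=x_i^p$. For one choice of the sign, the $\hat x_i$ satisfy the relations of $A(V)$.

(2) Let $\theta=\psi^*\alpha-\alpha=\sum\theta_idx_i$, so $\deg\theta_i<p-1$. The class is preserved if and only if $\MM_\theta$ splits over $K^p$, or equivalently over $\kk[V]^p$. This means that there is a closed form $\sum\beta_idx_i$ with $\beta_i^p+\partial_i^{p-1}\beta_i=\theta_i^p$. By comparing degrees, the only solution of these equations is $\beta_i=\theta_i$. So the condition is $d\theta=0$.
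\end{proof}

For a prime divisor $E$, let $\gr_EK$ be the associated graded ring of $K$ for $w_E$. Write $\sigma_E(f)$ for the symbol of $f$.

\begin{lemma}\label{extend}
Let $E$ be admissible. Suppose that $p$ exceeds the numbers $\lambda_i$ in \eqref{widths} and twice the pole order of $\alpha$ as a logarithmic form. Then
$$\hat w_E(u)=w_E(\nu(u))/q$$
is the degree function of a ring filtration on $\DD$ indexed by $\mathbb Z$, and $u\mapsto\sigma_E(\nu(u))^{1/q}$ induces an isomorphism of graded $\kk$-algebras $\gr\DD\cong\gr_EK$.
\end{lemma}

\begin{proof}
Let $\MM=\MM_\alpha\otimes K^p$ and $u_\xi=\xi-\alpha(\xi)$. Then
\begin{gather*}
[u_\xi,f]=\xi(f),\qquad[u_\xi,u_\eta]=u_{[\xi,\eta]}-d\alpha(\xi,\eta),\\
u_\xi^p=u_{\xi^{[p]}}+\alpha(\xi^{[p]})-\xi^{p-1}(\alpha(\xi)).
\end{gather*}
Put $u_i=u_{\xi_i}$ for the basis in \eqref{widths}. The ordered monomials in the $u_i$ with exponents less than $p$ form a $K$-basis of $\MM$. Filter $\MM$ by giving $u_i$ degree $\lambda_i/2>0$ and $f\in K$ degree $w_E(f)$.

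The term $\xi_i(f)$ has lower degree than $u_if$. The field $\xi_i^{[p]}$ is logarithmic, so by the assumption on $p$ the expression for $u_i^p$ has degree less than $p\lambda_i/2$. It remains to consider $u_{[\xi_i,\xi_j]}$. The function $\omega([\xi_i,\xi_j],\xi_k)$ has degree at most $\lambda_k$. The identity $d\omega(\xi_i,\xi_j,\xi_k)=0$ shows that it also has degree at most $\max(\lambda_i,\lambda_j)$. So the term of $u_{[\xi_i,\xi_j]}$ involving $u_{k\pm n}$ has degree at most
$$\min\bigl(\lambda_k,\max(\lambda_i,\lambda_j)\bigr)-\frac{\lambda_k}2\leq\frac{\max(\lambda_i,\lambda_j)}2<\frac{\lambda_i+\lambda_j}2.$$

Hence the filtration is multiplicative. The algebra $\gr\MM$ is generated over the central subring $\gr_EK$ by the $u_i$, with relations $u_i^p=0$ and $[u_i,u_j]=-\sigma_E(d\alpha(\xi_i,\xi_j))$. It is a matrix algebra over $\gr_EK$ and has a rank one idempotent of degree zero.

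Lift this idempotent to an idempotent $\varepsilon$ in the completion $\widehat\MM$. Then $\varepsilon\widehat\MM\varepsilon$ has associated graded ring $\gr_EK$. So it is a division algebra of dimension $p^N$ over the completion of $K^p$. It is Brauer equivalent to the completion of $\DD$ and has the same dimension, so the two are isomorphic. We obtain a filtration on $\DD$ and an isomorphism $\gr\DD\cong\gr_EK$ over $\gr_EK^p$.

Let $u\in\DD$ have symbol $\bar u$. The determinant of left multiplication by $u$ over $K^p$ is $\nu(u)^q$. Its symbol is the norm of $\bar u$ down to $\gr_EK^p$, which is $\bar u^{q^2}$. Therefore $\sigma_E(\nu(u))=\bar u^q$.
\end{proof}

We write $\hat v$ and $\hat v'$ for the extensions of $v$ and $v'$ to $\DD$. The last paragraph of the proof also applies to the Bernstein filtration, so $\hat v$ is the Bernstein degree and its symbols are the usual ones. Put $Z=(\kk[V]^\Gamma)^p$.

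\begin{defin}
A subalgebra $B\subset\DD^\Gamma$ is a \emph{standard order} if $Z\subset B$ and $\gr_{\hat v}B=\kk[V]^\Gamma$.
\end{defin}

For example, $A(V)^\Gamma$ is a standard order. Any standard order $B$ is a finite Cohen--Macaulay $Z$-module with $\Frac B=\DD^\Gamma$. Since $Z$ is normal, it is the center of $B$, and $\nu(B)\subset Z$. Since $\gr B$ is normal, $B$ is a maximal order. So at each height one prime of $Z$ it is conjugate to $A(V)^\Gamma$, and is therefore Azumaya.

\begin{theorem}\label{key}
Let $\phi$ be a complex polynomial symplectomorphism commuting with $\Gamma$. There is a finitely generated ring $R\subset\CC$, over which $V$, $\Gamma$ and $\phi$ are defined, such that for every homomorphism $R\to\kk$ and every standard order $B$,
$$\gr_{\hat v'}B=\kk[y_1,\dots,y_N]^\Gamma.$$
Moreover, $\hat v'([u,u'])\leq\hat v'(u)+\hat v'(u')-2$ for $u,u'\in B$, and the induced Poisson bracket is the standard one.
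\end{theorem}

\begin{proof}
Apply Theorem \ref{path} with $m=|\Gamma|$. For $L$ on the broken line from $L_0$ to $L_l$, put $\Lambda(L)=K_Y+\Delta+\lfloor L\rfloor$. As $L$ moves, this divisor jumps at finitely many rational points.

There is an ample divisor $\Delta'$ with support $\Delta$ and positive coefficients. For small $\epsilon>0$ we have $\Delta+\lfloor L\rfloor=\lceil L+\epsilon\Delta'\rceil$. So Kawamata--Viehweg vanishing gives
\begin{equation}\label{KV}
H^1(Y,\OO(\Lambda(L)))=0.
\end{equation}

By \eqref{canonical}, all boundary coefficients of $K_Y+\Delta+L$ are positive, so this divisor is big. Also, $\Delta+L=(\Delta-\epsilon\Delta')+(L+\epsilon\Delta')$ is $\QQ$-linearly equivalent to a klt boundary. By \cite[Theorem 1.2]{BCHM}, $K_Y+\Delta+L$ has a minimal model $Y'$, on which it becomes semiample. On a common resolution, its pullback is the sum of the pullback of this semiample divisor and an effective divisor that is exceptional over $Y'$. By Theorem \ref{path}, the latter contains every non-admissible component of $\Delta$.

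Choose $R$ so that $Y$, the numbers \eqref{widths}, the vanishings \eqref{KV}, and these decompositions at the jump points all persist over $\kk$. Invert enough primes for Lemmas \ref{brauer} and \ref{extend} to apply. From now on we work over $\kk$. The exceptional divisors remain fixed parts of the linear systems. So at each jump point $L$, the non-admissible components still lie in the stable base locus of $K_Y+\Delta+L$. Equivalently, for a nonconstant polynomial $f$,
\begin{equation}\label{maximum}
\max_i\frac{w_{E_i}(f)}{L(E_i)-\kappa(E_i)}\quad\text{is attained only at admissible }E_i.
\end{equation}

Consider the finite dimensional vector spaces
$$B(L)=\{u\in B:\hat w_{E_i}(u)\leq\Lambda(L)(E_i)\text{ for all admissible }E_i\}.$$
We claim that the difference
$$\delta(L)=\dim H^0(Y,\OO(\Lambda(L)))^\Gamma-\dim B(L)$$
is nondecreasing along the broken line.

Let $L$ be a jump point and $L'$ a point just before it. Put $\Lambda=\Lambda(L)$. Then $\Sigma=\Lambda-\Lambda(L')$ is a reduced divisor, along which $L$ has integer coefficients. Let $u\in B(L)$, and view the invariant polynomial $\nu(u)$ as a rational section of $\OO(q\Lambda)$. By \eqref{maximum}, its poles have order less than $q$, it has no pole along $\Sigma$, and it vanishes along the non-admissible components of $\Sigma$.

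For each component $E_i$ of $\Sigma$ define a rational section $s_i$ of $\OO(\Lambda)|_{E_i}$ as follows. If $E_i$ is admissible, $s_i$ is the class of $u$ in $\gr_{E_i}K$ in degree $\Lambda(E_i)$. Otherwise $s_i=0$. In both cases
$$s_i^q=\nu(u)|_{E_i}.$$
The poles of $s_i^q$ have order less than $q$, so $s_i$ is regular. The sections $s_i$ and $s_j$ agree on $E_i\cap E_j$, because their $q$-th powers do. As $\Sigma$ has simple normal crossings, the $s_i$ glue to an invariant section of $\OO(\Lambda)|_\Sigma$. We obtain a linear map
$$B(L)\to H^0(\Sigma,\OO(\Lambda)|_\Sigma)^\Gamma$$
with kernel $B(L')$. Together with \eqref{KV} for $L'$, this proves the claim.

By \eqref{canonical}, the sections of $\Lambda(L_l)$ are the polynomials with $v\leq d(m+N)-N$. Applying this description to reduced norms, we see that $B(L_l)$ is given by the same bound on $\hat v$. Since $B$ is standard, $\delta(L_l)=0$. Hence $\delta(L_0)\leq0$, which in the same way reads
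$$\dim\{u\in B:\hat v'(u)\leq m\}\geq\dim\kk[y]^\Gamma_{\leq m}.$$
On the other hand, the $q$-th power of any $\hat v'$-symbol of an element of $B$ lies in $\kk[y]^\Gamma$. So $\gr_{\hat v'}B\subset\kk[y]^\Gamma$, and equality holds in degrees at most $|\Gamma|$. These degrees generate $\kk[y]^\Gamma$, which proves the first assertion.

By Lemma \ref{brauer}(2), the automorphism $\phi^*$ of $K^p$ extends to $\DD$. The extension commutes with $\nu$, so it carries $\hat v$ and its symbols to $\hat v'$ and its symbols. The second assertion thus follows from the corresponding fact for the Bernstein filtration.
\end{proof}

\section{The action of Morita equivalences on the center}

We now show that, for suitable reductions, every $B_c$ becomes a standard order. We use the following known result. We write $\sigma$ for symbols in the standard filtration.

\begin{theorem}[Losev \cite{L1,L2}]\label{shift}
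The space of parameters has a basis $\delta_1,\dots,\delta_k$ such that, for every $c$ and $j$, there is a Harish-Chandra $B_{c+\delta_j}$-$B_c$-bimodule whose associated graded is a torsion-free $\CC[V]^\Gamma$-module of rank one.
\end{theorem}

In more detail, \cite{L1} identifies $B_c$ with the global sections of a quantization of a $\QQ$-factorial terminalization of $V/\Gamma$, whose period is an invertible affine function of $c$. The $\delta_j$ correspond to Chern classes of line bundles. The bimodules are the translation bimodules of \cite{L2}, that is, global sections of quantized line bundles (see also \cite{BPW}).

Embedding such a bimodule in $B_c$ as a right module, we get a nonzero right ideal $I\subset B_c$ with a commuting left action of $B_{c+\delta_j}$ such that
\begin{equation}\label{symbols}
\sigma(b\cdot u)=\sigma(b)\sigma(u),\qquad b\in B_{c+\delta_j},\ u\in I.
\end{equation}

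Fix a countable field $F_0\subset\CC$ containing the values of the $\delta_j$ and of the parameters under consideration. Write it as an increasing union of finitely generated rings $R_i$. By \cite[Theorem 4.1]{T}, each $R_i$ maps to $\mathbb F_p$ for infinitely many $p$. Choose homomorphisms $R_i\to\mathbb F_{p_i}$ with $p_1<p_2<\cdots$, and a nonprincipal ultrafilter on this set of primes. The words ``almost all $p$'' refer to this ultrafilter.

We obtain an embedding of $F_0$ in the ultraproduct of the fields $\overline{\mathbb F}_p$. That ultraproduct is algebraically closed, of characteristic zero and of cardinality continuum. So the embedding extends to an isomorphism of $\CC$ with it, which we fix.

Every finitely generated subring of $\CC$ now maps to $\overline{\mathbb F}_p$ for almost all $p$. We denote the resulting reductions by a subscript $p$. Conversely, a family of elements of $B_{c,p}$ of bounded degree defines an element of $B_c$, and the same holds for polynomials.

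\begin{prop}\label{standard}
Let $c$ take values in $F_0$. For almost all $p$ there is an embedding $B_{c,p}\subset\DD^\Gamma$ that preserves degrees and symbols, and whose image is a standard order.
\end{prop}

\begin{proof}
By generic freeness applied to $\gr I$, the ideal $I$ and property \eqref{symbols} reduce modulo almost all $p$. It follows that for almost all $p$, such an ideal exists for \emph{every} parameter over $\overline{\mathbb F}_p$. Otherwise a family of exceptions would define a complex parameter contradicting Theorem \ref{shift}.

For almost all $p$, the parameter $c_p$ is an $\mathbb F_p$-linear combination of the $\delta_j$. So it is reached from $0$ by repeatedly adding them. It suffices to show that over $\kk=\overline{\mathbb F}_p$, an embedding for one parameter $c$ gives an embedding for $c+\delta_j$.

Consider the ring $B'=\{u\in\DD^\Gamma:uI\subset I\}$, which contains $Z$. The left action on $I$ gives a homomorphism $B_{c+\delta_j}\to B'$. It preserves degrees and symbols by \eqref{symbols}. The ring $\gr B'$ preserves the nonzero ideal $\gr I$ of the normal domain $\kk[V]^\Gamma$, so $\gr B'\subset\kk[V]^\Gamma$. Hence the homomorphism is bijective and $B'$ is standard.
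\end{proof}

From now on all parameters take values in $F_0$, and we fix these embeddings. We use the double centralizer property $H_c=\End_{B_c}(H_ce)$ and its left-right mirror, which hold over $\CC$ and in large characteristic \cite{EG,BC}. In particular, the center of $H_{c,p}$ is also identified with $Z$. As before, $A_c$ stands for $H_c$ or $B_c$.

Let $M$ be an invertible $A_{c'}$-$A_c$-bimodule. For almost all $p$ its reduction is invertible, and defines an automorphism $\Xi_p$ of $Z$ by $mz=\Xi_p(z)m$. Taking $p$-th roots, we regard $\Xi_p$ as an automorphism of $\kk[V]^\Gamma$.

\begin{lemma}
The automorphisms $\Xi_p$ define an element $\Xi(M)\in G$.
\end{lemma}

\begin{proof}
Choose generators $m_i$ of $M$ as a right module, and a right module map $\lambda:M\to A_c$ with $\lambda(m_1)\neq0$. Considering the action of generators of $A_{c'}$, we find $C$ independent of $p$ such that each $z'\in Z$ satisfies $z'm_1=\sum m_ia_i$ with $\deg a_i\leq C(\deg z'+1)$. Applying $\lambda$ and enlarging $C$, we get $\deg\Xi_p^{-1}(z')\leq C(\deg z'+1)$. By symmetry the same holds for $\Xi_p$.

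So the $\Xi_p^{\pm1}$ have bounded degree and define an automorphism of $\CC[V]^\Gamma$. It lifts to an automorphism $\psi$ of $V$. Since $\Xi_p$ comes from a Morita equivalence, it preserves the Brauer class of $\DD^\Gamma$. Hence $\psi_p$ preserves the class of $\DD=\DD^\Gamma\otimes_{\Frac Z}K^p$, and $\psi$ is symplectic by Lemma \ref{brauer}(2).
\end{proof}

The map $\Xi$ is compatible with composition. We also apply it to algebra isomorphisms.

\begin{lemma}\label{affine}
\begin{enumerate}
\item Let $f:B_c\to B_{c'}$ be a filtered isomorphism such that $\gr f$ is induced by $\ell\in Sp(V)$. Then $\Xi(f)$ is the composition of $\ell$ with a translation by a vector in $V^\Gamma$.
\item Every affine element of $G^\circ$ has the form $\Xi(f)$ for an automorphism $f$ of $H_c$ that fixes $\Gamma$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The automorphism $\Xi(f)$ preserves degrees of invariants and has associated graded $\ell$. The degree has a unique extension from $\CC(V)^\Gamma$ to $\CC(V)$. So a lift of $\Xi(f)$ is affine, and it sends $0$ to a $\Gamma$-fixed vector.

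(2) Affine symplectic maps commuting with $\Gamma$ act on the generators of $H_c$ and preserve the relations. By (1), it suffices to treat translations. For an invariant linear generator $u$, the central element $u^p$ agrees with the function $u^p\in Z$ up to a constant. The substitution $u\mapsto u+t$ sends it to $u^p+t^p$. So $\Xi$ sends each translation to itself.
\end{proof}

The use of the class group in the next result follows \cite[Theorem 3.2]{T}.

\begin{prop}\label{kernel}
\begin{enumerate}
\item If $\Xi(M)=1$, then $M$ is Harish-Chandra. If $f:B_c\to B_{c'}$ is an isomorphism with $\Xi(f)=1$, then $f$ is filtered and $\gr f$ is the identity.
\item The kernel of $\Xi:\Pic(A_c)\to G$ embeds in $\Gamma^*$.
\item The map $\Xi:\Aut(B_c)\to G$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $I=eMe$ if $A=H$, and $I=M$ if $A=B$. This is a finitely generated torsion-free right $B_c$-module whose endomorphism ring is the domain $B_{c'}$. So it has rank one, and we identify it with a right ideal of $B_c$. The left action is then given by a homomorphism $\iota:B_{c'}\to\Frac B_c$. If $\Xi(M)=1$, then $\iota_p$ extends to a $Z$-linear automorphism of $\DD^\Gamma$. Such an automorphism preserves $\nu$, hence degrees and symbols. So $\iota$ preserves degrees and symbols, and $I$ is Harish-Chandra for the filtration induced from $B_c$. The same argument applies to $f$.

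(2) Let $M$ be in the kernel. The algebra $A_{c,p}$ is reflexive over $Z$ and Azumaya in codimension one. For $H_{c,p}$ this follows from the PBW and double centralizer properties. Therefore the centralizer of $A_{c,p}$ in $M_p$ is a reflexive $Z$-module of rank one. Its class is multiplicative in $M$, and is trivial only if $M_p\cong A_{c,p}$. The class group of $Z$ is $\Gamma^*$. Taking the value of the class for almost all $p$, we get a homomorphism from the kernel to $\Gamma^*$.

Suppose that $M$ maps to $1$. Then $I_p=u_pB_{c,p}$, where $\iota_p(b)u_p=u_pb$ for all $b$. The degree of $u_p$ is at most that of a fixed nonzero element of $I$. So the $u_p$ define $u\in B_c$ with $\iota(b)u=ub$. Dividing generators of $I$ by $u_p$ gives elements of bounded degree, so $I=uJ$ for a right ideal $J\subset B_c$. Almost all reductions of $B_c/J$ vanish, so $J=B_c$ by generic freeness. Thus $I\cong B_c$ as a bimodule.

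If $A=H$, then $M$ is projective on each side, and the double centralizer property gives $M=\Hom_{B_c}(H_ce,\Hom_{B_c}(eH_c,I))$. So $M\cong H_c$.

(3) The units of $B_c$ are scalars, so $\Aut(B_c)$ embeds in $\Pic(B_c)$. An automorphism in the kernel has finite order by (2), and is locally unipotent by (1). Hence it is the identity.
\end{proof}

\section{The proofs of the main results}

\begin{prop}\label{lift}
Let $\phi$ be a polynomial symplectomorphism commuting with $\Gamma$, such that $\phi(0)=0$ and $d\phi(0)=1$. There are an element $F\in B_c[s]$ and a $\CC[s]$-algebra automorphism $\theta$ of $B_c[s]$ such that
$$\theta_0=1,\qquad(\partial_s+\ad F)\circ\theta=\theta\circ\partial_s,$$
and $\Xi(\theta_1)$ equals $\phi^*$ up to a translation by a vector in $V^\Gamma$. Here $\theta_0$ and $\theta_1$ are the specializations at $s=0$ and $s=1$.
\end{prop}

\begin{proof}
The maps $\phi_s(z)=s^{-1}\phi(sz)$ form a polynomial family of symplectomorphisms with $\phi_0=1$ and $\phi_1=\phi$. Put $y_i=x_i\circ\phi_s\in\CC[V][s]$. The family has a Hamiltonian $f\in\CC[V]^\Gamma[s]$, satisfying $\partial_sy_i+\{f,y_i\}=0$.

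Let $\tilde V=V\oplus\CC^2$, where $\CC^2$ has $\Gamma$-invariant coordinates $s,\tau$ with $\{\tau,s\}=1$. The functions $y_1,\dots,y_N,\,s,\,\tau+f$ are the components of a symplectomorphism of $\tilde V$ commuting with $\Gamma$. The spherical algebra for $\tilde V$ is $\tilde B=B_c\otimes A(\CC^2)$. Tensoring our embeddings with $A(\kk^2)$ makes its reductions standard orders, so Theorem \ref{key} applies to them.

For almost all $p$ we thus find $\hat\tau_p\in\tilde B_p$ with $\hat v'(\hat\tau_p)=1$ and symbol $\tau+f$. The generator $s$ has reduced norm equal to a power of $s$, so it has $\hat v'$-degree one and symbol $s$. By Theorem \ref{key}, $[\hat\tau_p,s]=1$, and $\ad\hat\tau_p$ strictly lowers $\hat v'$.

Taking reduced norms gives $\hat v\leq d\hat v'$ and $\hat v'\leq d\hat v$ on $\tilde B_p$, with $d$ independent of $p$. Therefore the $\hat\tau_p$ define an element $\hat\tau\in\tilde B$ with $[\hat\tau,s]=1$, and the derivation $\partial=\ad\hat\tau$ is locally nilpotent. The centralizer of $s$ in $\tilde B$ is $B_c[s]$. So $\hat\tau=\tau+F$ with $F\in B_c[s]$, and $\partial$ acts on $B_c[s]$ as $\partial_s+\ad F$.

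Since $\partial s=1$, evaluation at $s=0$ maps the kernel of $\partial$ in $B_c[s]$ isomorphically onto $B_c$. Its inverse is
$$\theta(b)=\sum_{j\geq0}\frac{(-s)^j}{j!}\partial^j(b).$$
This extends to a $\CC[s]$-algebra automorphism $\theta$ with $\theta_0=1$ and $\partial\theta=\theta\partial_s$.

It remains to compute $\Xi(\theta_1)$. The automorphism $\Psi=\exp\partial$ of $\tilde B$ sends $s$ to $s+1$ and fixes $\theta(B_c)$. So the isomorphism
$$B_c[s]/(s-1)\to B_c[s]/(s)$$
induced by $\Psi$ is $\theta_1^{-1}$. The algebra $\tilde B_p$ with the filtration $\hat v'$ has generators of bounded Bernstein degree. On them, $\Psi_p$ is given by the reduction of a fixed truncation of the exponential series. Hence $\Psi_p$ preserves $\hat v'$ and acts trivially on the associated graded.

As in Lemma \ref{affine}(1), $\Xi(\Psi)$ is then a translation by a $\Gamma$-fixed vector in the coordinates $y,s,\tau+f$. In particular it sends $y$ to $y+t$ for some $t\in V^\Gamma$, and $s$ to $s+1$. Specializing, we see that $\Xi(\theta_1^{-1})$ sends $g(\phi(x))$ to $g(x+t)$ for every $g\in\CC[V]^\Gamma$.
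\end{proof}

Every element of $G^\circ$ is the product of an affine element and one as in Proposition \ref{lift}. So by Lemma \ref{affine}(2) and Proposition \ref{kernel}(3), for each $g\in G^\circ$ there is a unique $\hat g\in\Aut(B_c)$ with $\Xi(\hat g)=g$. The map $g\mapsto\hat g$ is a homomorphism.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{kernel}(3), $\Xi$ is injective on $\Iso(B_c,B_{c'})$. We determine its image. Let $g\in G$. A linear element of the coset $gG^\circ$ gives an isomorphism $B_c\to B_{gc}$. By Lemma \ref{affine}(1), we can compose it with a lift of an element of $G^\circ$ to get $f_g:B_c\to B_{gc}$ with $\Xi(f_g)=g$.

If $\Xi(f)=g$ for some $f:B_c\to B_{c'}$, then $\Xi(f\circ f_g^{-1})=1$. So $gc\sim c'$ by Proposition \ref{kernel}(1). Conversely, suppose that $gc\sim c'$. By Lemma \ref{affine} there is an isomorphism $B_{gc}\to B_{c'}$ on which $\Xi$ is trivial. Composing it with $f_g$ shows that $g$ is in the image.
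\end{proof}

To pass to $H_c$, consider the right $B_c$-module $P=H_ce$. For $\psi\in\Aut(B_c)$, let $P^\psi$ be $P$ with the action twisted by $\psi$. Let $\add P$ be the class of direct summands of finite direct sums of copies of $P$.

\begin{lemma}\label{add}
For every $g\in G^\circ$ we have $\add P^{\hat g}=\add P$.
\end{lemma}

\begin{proof}
The automorphisms with this property form a group. It contains those coming from Lemma \ref{affine}(2), so it suffices to treat $\theta_1$ from Proposition \ref{lift}.

Consider the right $B_c[s]$-modules $Q=P[s]$ and $Q'=P[s]^\theta$. Both have endomorphism ring $H_c[s]$. Define $\nabla u=\partial_su$ on $Q$, and $\nabla u=\partial_su-uF$ on $Q'$, where $uF$ is the untwisted product. On both modules,
$$\nabla(u\cdot b)=\nabla(u)\cdot b+u\cdot\partial_sb.$$
So $\nabla$ acts on the $\Hom$ and $\Ext$ groups between them, with $[\nabla,s]=1$. On both endomorphism rings it acts as $\partial_s$.

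The group $\Ext^1_{B_c[s]}(Q,Q')$ is a finitely generated module over the Noetherian ring $H_c[s]$. So its $s$-power torsion, which is stable under $\nabla$, is killed by some $s^k$. The identity $[\nabla,s^k]=ks^{k-1}$ shows by descending induction that this torsion is zero. Hence the identity map of $P=Q/sQ=Q'/sQ'$ lifts to a map $Q\to Q'$. In the same way it lifts to a map $Q'\to Q$.

Let $J\subset\End(Q)=H_c[s]$ be the ideal spanned by the maps that factor through $Q'$. It is stable under $s$ and $\partial_s$, so $J=J_0[s]$ for an ideal $J_0\subset H_c$. The lifts just constructed show that $1\in J_0$. Thus $Q\in\add Q'$, and symmetrically $Q'\in\add Q$. Now put $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morita}]
(1) The homomorphism is $\Xi$, and its kernel is described in Proposition \ref{kernel}(2). For $A=B$, let $M_g$ be the bimodule given by $\hat g$. For $A=H$, put
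$$M_g=\Hom_{B_c}(P,P^{\hat g}).$$
By Lemma \ref{add}, composition of maps gives isomorphisms $M_g\otimes_{H_c}M_{g'}\cong M_{gg'}$, and $M_1=H_c$. So $g\mapsto M_g$ is a homomorphism to $\Pic(H_c)$. The bimodule $eM_ge$ is the one given by $\hat g$, hence $\Xi(M_g)=g$.

(2) Let $M$ be an invertible $A_{c'}$-$A_c$-bimodule. Choose a linear $\ell$ in the coset $\Xi(M)G^\circ$, and let $M_\ell$ be the bimodule of the resulting isomorphism $A_c\to A_{\ell c}$. By Lemma \ref{affine}(1), the element $g=\Xi(M_\ell)^{-1}\Xi(M)$ lies in $G^\circ$. Then $M\cong M'\otimes M_\ell\otimes M_g$ with $\Xi(M')=1$, and $M'$ is Harish-Chandra by Proposition \ref{kernel}(1).
\end{proof}

\section{Rational Cherednik algebras of type A}

Let $\Gamma=S_m$ with $m\geq3$, and let $\mathfrak h$ be its reflection representation. The symplectic reflections in $V=\mathfrak h\oplus\mathfrak h^*$ are the transpositions, so there is a single parameter $c$.

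\begin{proof}[Proof of Theorem \ref{typeA}]
A symplectomorphism normalizing $S_m$ induces an automorphism of $S_m$ that preserves the set of transpositions. Such an automorphism is inner, so $G=G^\circ$. Since $S_m$ has trivial center, $G$ is the group of equivariant polynomial symplectomorphisms of $V$. It fixes every $c$, and Theorem \ref{main} gives $\Aut(B_c)\cong G$.

The same theorem shows that $B_c\cong B_{c'}$ if and only if $c\sim c'$. The Namikawa--Weyl group has order two and acts by $c\mapsto-1-c$ \cite{BEG,L1}.

Finally, by Theorem \ref{morita}, $\Pic(H_c)$ is a split extension of $G$ by a subgroup of $S_m^*=\mathbb Z/2\mathbb Z$. A normal subgroup of order at most two is central, so the extension is a direct product.
\end{proof}

\end{document}
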